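\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\inv}{^{-1}}
\newcommand{\tall}{\mathrm{tall}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\PhiT}{$\Phi$-$T$}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{refTheorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}

\begin{document}

\title[Classification of complexity one actions]
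{The classification of complexity one Hamiltonian torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complexity one Hamiltonian torus actions whose moment map is proper as a map to a convex open set, and in particular all the compact ones. Karshon and Tolman classified these spaces locally, and globally when they are ``tall'', meaning that no reduced space is a point. We remove that assumption. Every complexity one space is determined by its Duistermaat--Heckman measure and its painting, and we list the values that these invariants take. As an application, the non-K\"ahler examples of Tolman and of Woodward are determined by their X-rays up to equivariant symplectomorphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a torus $T$ of positive dimension, with Lie algebra $\ft$ and integral lattice $\ell\subset\ft$. Suppose that $T$ acts effectively on a connected symplectic manifold $(M,\omega)$ with a moment map $\Phi\colon M\to\ft^*$, so that
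\[
\iota(X_M)\omega=-d\langle\Phi,X\rangle \qquad\text{for all } X\in\ft .
\]
Compact spaces with $\dim M=2\dim T$ were classified by Delzant \cite{De}. This paper concerns the next case.

\begin{Definition}
We call $(M,\omega,\Phi,U)$ a \textbf{complexity one space} if $\dim M=2\dim T+2$ and $\Phi$ is proper as a map to the convex open set $U\subseteq\ft^*$. An \textbf{isomorphism} is an equivariant symplectomorphism that intertwines the moment maps. A point of $\Delta:=\Phi(M)$ is \textbf{short} if its preimage is a single orbit, and \textbf{tall} otherwise. We write $\Delta_\tall$ for the set of tall values and $M_\tall$ for its preimage. The space is \textbf{tall} if $M=M_\tall$.
\end{Definition}

Karshon \cite{K} classified the compact complexity one spaces of dimension four. In arbitrary dimension, Karshon and Tolman \cite{KT1} proved a local uniqueness theorem: the Duistermaat--Heckman measure, the genus, and the isotropy data over $\alpha$ determine the space over a neighborhood of $\alpha$. They went on to prove global uniqueness \cite{KT2} and global existence \cite{KT3} for tall spaces. Tallness is a serious restriction; for instance, it excludes every compact space with isolated fixed points. In the introduction to \cite{KT2} they predicted that any complexity one space is determined by its tall part, and noted that a proof would need a form of Smale's theorem on diffeomorphisms of the sphere. To our knowledge this has remained open; see \cite[\S4]{GKZ1} and \cite{L} for work on spaces that are not tall. We prove the prediction and complete the classification.

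The invariants are those of \cite{KT2}, evaluated on the tall part. The \textbf{Duistermaat--Heckman measure} is the image of Liouville measure under $\Phi$. It has a continuous density $\rho$ on $\Delta$, the \textbf{Duistermaat--Heckman function}. The \textbf{label} of an orbit is its stabilizer, together with the isomorphism class of the representation on the symplectic slice. An orbit in $M_\tall$ is \textbf{exceptional} if all other nearby orbits in its moment fiber have smaller stabilizers. The \textbf{skeleton} is the set $S\subset M_\tall/T$ of exceptional orbits, with its topology, its labels, and its map to $U$. We denote every map induced by the moment map by $\Phi$.

\begin{Definition}
A \textbf{painting} of $S$ is a continuous map $f$ from $S$ to a closed connected oriented surface $\Sigma$ such that $(f,\Phi)$ is one-to-one. Paintings $f\colon S\to\Sigma$ and $f'\colon S'\to\Sigma'$ are \textbf{equivalent} if there are a homeomorphism $i\colon S\to S'$ preserving $\Phi$ and the labels, and an orientation preserving homeomorphism $\kappa\colon\Sigma\to\Sigma'$, such that $\kappa\circ f$ and $f'\circ i$ are homotopic through paintings.
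\end{Definition}

There is a homeomorphism $M_\tall/T\cong\Sigma\times\Delta_\tall$ over $\Delta_\tall$ that preserves the orientations of the fibers. Restricting its first component to $S$ gives the \textbf{painting of $M$}, which is well defined up to equivalence (Section~\ref{sec:paint}). The painting records the skeleton and the \textbf{genus} of $\Sigma$.

\begin{Theorem}[Global Uniqueness]\label{thm:unique}
Two complexity one spaces over $U$ are isomorphic if and only if they have the same Duistermaat--Heckman measure and equivalent paintings.
\end{Theorem}

Both invariants can be read from $M_\tall$, so we obtain the statement predicted in \cite{KT2}.

\begin{Corollary}
Two complexity one spaces over $U$ are isomorphic if and only if their tall parts are isomorphic.
\end{Corollary}

The triple $(\Delta,\rho,S)$ obeys explicit local conditions, listed in Definition~\ref{def:admissible}; a triple that obeys them is called \emph{admissible}. There is just one further constraint.

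\begin{Theorem}[Global Existence]\label{thm:exist}
A triple $(\Delta,\rho,S)$ and a painting $f\colon S\to\Sigma$ arise from a complexity one space over $U$ if and only if the triple is admissible and, in case $\rho$ vanishes somewhere, $\Sigma$ is a sphere.
\end{Theorem}

Here is the plan of the proof. Equivalent paintings give a homeomorphism between the quotients that preserves the moment map and the labelled skeleton. We show that any such homeomorphism can be deformed to a diffeomorphism, and that this can be done in families and relative to a set of parameters. Near one moment fiber, we compare both the homeomorphisms and the diffeomorphisms with a small class of rigid maps. A deformation can be cut off by a function of the moment map, so the local statement globalizes by Gromov's method for flexible sheaves \cite[\S2.2]{Gr}. The same smoothing result lets us glue local pieces, which gives existence.

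The local analysis of tall fibers, the passage from quotients to symplectic manifolds, and the use of rigid maps all come from \cite{KT1,KT2}. We do not use the uniqueness theorem of \cite{KT2}, and so we obtain a new proof of it along the way. The tall case of Theorem~\ref{thm:exist} is quoted from \cite{KT3}.

We end with an application. A compact six dimensional complexity one space is \textbf{GKM} if its fixed points are isolated and the three weights at each of them are pairwise linearly independent. Its orbits of dimension at most one then form a \textbf{graph}, in which we record the moment value of each vertex and the weight of each oriented edge.

\begin{Theorem}\label{thm:six}
Let $M$ and $M'$ be six dimensional GKM complexity one spaces with connected stabilizers and isomorphic graphs. Assume that no line segment lies in the moment images of three different edges. Then $M$ and $M'$ are isomorphic.
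\end{Theorem}

Goertsches, Konstantis, and Zoller proved that the graph determines such a manifold up to non-equivariant diffeomorphism \cite{GKZ1}; they study the equivariant problem without symplectic forms in \cite{GKZ2}. Theorem~\ref{thm:six} applies to the examples of Tolman \cite{To} and Woodward \cite{W}; see Example~\ref{ex:TW}.

\section{Background}

This section collects the results that we quote. Numbers in \cite{KT1} refer to its first arXiv version. For a space $N$ with a map to $\ft^*$, we write $N|_V$ for the part that lies over $V$. We identify $S^1$ with $\R/\Z$ and give the weight lattice covolume one, so that $\rho$ is the area of the reduced space. The set $\Delta$ is convex and the moment fibers are connected \cite{LMTW}; hence $M|_V$ is again a complexity one space whenever $V\subseteq U$ is convex, open, and meets $\Delta$.

\subsection*{Models}
By the local normal form theorem \cite{GS,M}, a neighborhood of an orbit over $\alpha$ is isomorphic to a neighborhood of the \textbf{central orbit} $\{[t,0,0]\}$ in a \textbf{model}
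\[
Y=T\times_H\C^{n+1}\times\fh^0,\qquad \Phi[t,z,\nu]=\alpha+\Phi_H(z)+\nu .
\]
Here $H$ is the stabilizer, $n=\dim H$, the map $\Phi_H$ is the quadratic moment map, and $\ft^*=\fh^*\oplus\fh^0$ by means of a fixed inner product. The group $H$ acts on $\C^{n+1}$ as the kernel of a character $\prod_{j=0}^n z_j^{\xi_j}$ of $(S^1)^{n+1}$, where $\xi\in\Z^{n+1}$ is nonzero and is determined up to sign. The \textbf{dilations} $\mu_s[t,z,\nu]=[t,sz,s^2\nu]$, for $s>0$, preserve labels and cover the maps $x\mapsto\alpha+s^2(x-\alpha)$.

The torus $T\times_H(S^1)^{n+1}$ makes $Y$ toric. Identify this torus with $T\times S^1$ so that the above character becomes the second projection. The $j$th coordinate circle is then generated by a vector $v_j=(u_j,\xi_j)\in\ell\times\Z$, and the toric moment image is
\begin{equation}\label{cone}
\{(x,r)\in\ft^*\times\R \mid \langle x-\alpha,u_j\rangle+\xi_jr\ge0\text{ for all }j\}.
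\end{equation}
The $v_j$ are linearly independent, and the $j$th inequality is an equality exactly where $z_j=0$. The label of the central orbit is equivalent to the set $\{v_j\}$, taken up to the sign of $\xi$ and up to the \textbf{shears} $u_j\mapsto u_j+\xi_ju$, where $u\in\ell$.

Let $J_+$, $J_-$, and $J_0$ be the sets of indices for which $\xi_j$ is positive, negative, and zero. Put
\[
m_\pm(x)=\min_{j\in J_\pm}\frac{\langle x-\alpha,u_j\rangle}{|\xi_j|},
\qquad P_\pm(z)=\prod_{j\in J_\pm}z_j^{|\xi_j|}.
\]
The model is \textbf{short} if $J_+$ and $J_-$ are both nonempty. This happens exactly if the central orbit is a whole moment fiber, and then $\Phi$ is proper on $Y$. Otherwise the model is \textbf{tall}; we then take $\xi\ge0$ and write $P=P_+$.

An orbit in $Y$ has a \textbf{vanishing set} $I=\{j\mid z_j=0\}$. An orbit over a tall value is exceptional exactly if $\sum_{j\in I}|\xi_j|\ge2$. In that case its stabilizer is $H\cap(S^1)^I$, which has dimension $|I|-1$, and its label corresponds to $\{v_j\}_{j\in I}$. A non-exceptional orbit over a tall value has the model $Y_0\times\C$, where $Y_0$ is the toric $T$-model whose moment image agrees with $\Delta$ near that value. For these facts see \cite[\S\S4--7]{KT1} and \cite[\S2]{L}.

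\begin{Definition}\label{def:admissible}
Let $\Delta$ be a nonempty convex relatively closed subset of $U$, let $\rho\colon\Delta\to[0,\infty)$ be a function, and let $S$ be a labelled space with a continuous map $\Phi\colon S\to\{\rho>0\}$. The triple $(\Delta,\rho,S)$ is \textbf{admissible} if each $\alpha\in\Delta$ is the center of a ball over which one of the following holds.
\begin{enumerate}
\item[(T)] The set $\Delta$ is a unimodular cone at $\alpha$. The space $S$ is the disjoint union of the skeleta of finitely many tall models $Y_i$, each having that cone as its moment image and an exceptional central orbit over $\alpha$. Finally, $\rho>0$, and $\rho-\sum_i m_+^{Y_i}$ has the form $\langle x,u\rangle+\text{constant}$ with $u\in\ell$.
\item[(S)] The data $\Delta$, $\rho$, and $S$ are the moment image, the function $m_++m_-$, and the skeleton of a short model with central orbit over $\alpha$.
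\end{enumerate}
\end{Definition}

A unimodular cone at $\alpha$ is a set $\alpha+\R_{\ge0}^k\times\R^{\dim T-k}$, written in a basis of the weight lattice. In the language of \cite{KT3}, the function $m_+$ plus a constant is the Duistermaat--Heckman function of a truncation of the model, and (T) says that $\Delta$, $S$, and $\rho$ are compatible.

\begin{refTheorem}[{\cite[\S1, Theorem 3]{KT3}}]\label{tall existence}
The triple of a tall complexity one space satisfies \textup{(T)} at every point. Conversely, every triple that satisfies \textup{(T)} at every point, with any painting, arises from a tall complexity one space.
\end{refTheorem}

\subsection*{Quotients}
Following \cite{KT1}, a \textbf{\PhiT-diffeomorphism} is an equivariant diffeomorphism that preserves the moment map and the orientation. A \textbf{$\Phi$-diffeomorphism} is a homeomorphism of quotients that lifts to a \PhiT-diffeomorphism near each orbit. By a theorem of Haefliger and Salem \cite{HS}, two lifts of the same map differ by the action of a smooth invariant $T$-valued function.

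\begin{refTheorem}[{\cite[Lemma 4.9, Lemma 3.5, Proposition 3.3]{KT1}}]\label{lifting}
Let $M$ and $M'$ be complexity one spaces over $U$ with the same Duistermaat--Heckman measure. Assume, for both spaces, that the restriction $H^2(M/T;\Z)\to H^2(\Phi\inv(y)/T;\Z)$ is one-to-one for some regular value $y$.
\begin{enumerate}
\item Every $\Phi$-diffeomorphism $M/T\to M'/T$ lifts to a \PhiT-diffeomorphism.
\item If $g\colon M\to M'$ is a \PhiT-diffeomorphism, then $g^*\omega'-\omega$ is the differential of a basic one-form, and $M$ and $M'$ are isomorphic.
\end{enumerate}
\end{refTheorem}

The next lemma is a variant of \cite[Lemma 3.6]{KT1}. It shows in particular that $\Phi$-diffeomorphisms preserve labels.

\begin{Lemma}\label{slice}
Let $\omega_1,\dots,\omega_k$ be invariant symplectic forms near a point $y$ of a complexity one space, with the same moment map and orientation. On the slice $E=\ker d\Phi_y/T_y(T\cdot y)$, all convex combinations of these forms are nondegenerate and define the same label.
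\end{Lemma}

\begin{proof}
For $X\in\fh$, the form $-\omega_i(X\,\cdot,\cdot)$ on $E$ is the Hessian of $\langle\Phi,X\rangle$, so it is independent of $i$. Thus the forms agree on $\fh E$, and for each of them the decomposition $E=\fh E\oplus E^\fh$ is orthogonal. Since $\fh$ acts faithfully and $\dim E=2\dim\fh+2$, we have $\dim E^\fh\le2$. The forms induce the same orientation on $E^\fh$, so there they are positive multiples of one another.
\end{proof}

\begin{refTheorem}[{\cite[Definitions 8.4 and 9.4, Lemma 9.7]{KT1}}]\label{flat}
Let $\alpha$ be a tall value, and let $Y_i$ be the models of the exceptional orbits over $\alpha$. There are a ball $V$ about $\alpha$, a smooth closed oriented surface $\Sigma$ with disjoint coordinate discs $\{|w_i|<\epsilon\}$ centered at points $q_i$, and a homeomorphism
\[
(M/T)|_V\cong\Sigma\times(V\cap\Delta)
\]
over $V$ with the following properties. Off the sets $\{q_i\}\times(V\cap\Delta)$, it is a diffeomorphism and there are no exceptional orbits. The preimage in $M$ of the $i$th disc is \PhiT-diffeomorphic to $\{|P|<\epsilon\}\subset Y_i|_V$, in such a way that $w_i=P$.
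\end{refTheorem}

This homeomorphism is called a \textbf{flattening}. In any trivialization $\Sigma\times A$ of the quotient over a convex set $A$ of tall values, let $S_x\subset\Sigma$ be the labelled set of exceptional orbits over $x$. We call $c\in A$ a \textbf{center} if, for all $x\in A$ and $0<s\le1$,
\begin{equation}\label{center}
S_{c+s(x-c)}=S_x\ \text{ as labelled sets},\qquad S_x\subseteq S_c\ \text{ as sets}.
\end{equation}
The dilations show that $\alpha$ is a center of the flattening.

\subsection*{Surfaces}
We use two classical facts. All the maps in them preserve orientation.

\begin{refTheorem}\label{surfaces}
\ 
\begin{enumerate}
\item For a closed oriented surface and a finite subset $F$, the inclusion of the diffeomorphisms fixing $F$ pointwise into the homeomorphisms fixing $F$ pointwise is a weak homotopy equivalence.
\item For $F\subseteq\{0,\infty\}\subset\CP^1$, the inclusion of the rotations fixing $F$ pointwise into the homeomorphisms fixing $F$ pointwise is a weak homotopy equivalence.
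\end{enumerate}
\end{refTheorem}

For $F=\emptyset$, see \cite{Kn,Sm,Ha,EE,Ep}. The other cases follow from the fibrations given by evaluation at the points of $F$.

\section{Short fibers}

In this section we describe the quotient near a short value, and we show that the model there can be recovered from the nearby tall fibers.

\begin{Lemma}\label{short model}
Let $Y$ be a short model with central orbit over $\alpha$, let $V$ be a ball about $\alpha$, and let $A$ be the set of tall values in $V$.
\begin{enumerate}
\item The Duistermaat--Heckman function of $Y$ is $m_++m_-$. It is positive exactly at the tall values, and $A$ is convex.
\item The map $([P_+:P_-],\Phi)$ is a homeomorphism from $(Y/T)|_A$ to $\CP^1\times A$. This trivialization has a center $c$, and $S_c\subseteq\{0,\infty\}$.
\item If $S_c=\{0,\infty\}$, the two labels are different. The set $S_c$ is empty exactly if $\xi=(1,-1,0,\dots,0)$ up to order.
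\end{enumerate}
\end{Lemma}

\begin{proof}
Provided that $\langle x-\alpha,u_j\rangle\ge0$ for $j\in J_0$, the fiber of the cone \eqref{cone} over $x$ is the interval $-m_+(x)\le r\le m_-(x)$. The functions $m_\pm$ are concave. This proves (1).

The monomials $P_+$ and $P_-$ transform by the same character of $H$, so their ratio is defined on $Y/T$. For tall $x$, its modulus increases strictly from $0$ to $\infty$ along the interval, and the extra circle rotates its argument with speed one. So the map in (2) is a proper continuous bijection, and hence a homeomorphism.

Since the $v_j$ are independent, for small $\epsilon>0$ there is a point $(c,r)$ with $c\in V$ at which the $j$th affine function in \eqref{cone} equals $\epsilon|\xi_j|$ for $j\in J_-$ and vanishes for all other $j$. The interval over $c$ is then $[r,r+\epsilon]$. Its endpoints have the vanishing sets $J_+\cup J_0$ and $J_-\cup J_0$. For $x\in A$, the lower endpoint over $x$ has a vanishing set $I\subseteq J_+\cup J_0$ that meets $J_+$. Every point other than $(c,r)$ on the segment joining these two lower endpoints has the same vanishing set $I$, and so is itself a lower endpoint. The same holds for upper endpoints, and only endpoints can be exceptional. This gives \eqref{center}.

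The point $0$ over $c$ is exceptional exactly if $\sum_{j\in J_+}\xi_j\ge2$. In that case its stabilizer contains a nontrivial element of $(S^1)^{J_+}$, while the stabilizer of $\infty$ does not. Together with the symmetric statement, this proves (3).
\end{proof}

\begin{Lemma}\label{same model}
Let $Y$ and $Y'$ be short models with central orbits over $\alpha$. Suppose that over some ball about $\alpha$ they have the same Duistermaat--Heckman measure and isomorphic skeleta. Then their central orbits have the same label.
\end{Lemma}

\begin{proof}
The $u_j$ with $j\in J_0$ are the primitive inward normals to those facets of the moment image that contain tall values. So they are the same for both models.

By \eqref{center}, each skeleton has at most one component in $\{0\}\times A$ and at most one in $\{\infty\}\times A$. After changing the sign of $\xi'$ if necessary, we may assume that the isomorphism respects this division. If there is a component at $0$, then among its labels the one whose stabilizer has the largest dimension corresponds to $\{v_j\}_{j\in J_+\cup J_0}$. If there is none, then $J_+$ consists of one index $j$, with $\xi_j=1$, and likewise for $Y'$. In either case $\{v_j\}_{j\in J_+}$ and $\{v'_j\}_{j\in J'_+}$ differ by a shear. The same is true for $J_-$.

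Shear $Y'$ so that the vectors with positive $\xi_j$ agree, and let the vectors with negative $\xi_j$ differ by the shear by $u\in\ell$. Then $m'_+=m_+$ and $m'_-=m_--\langle x-\alpha,u\rangle$. The sums $m_++m_-$ and $m'_++m'_-$ agree on an open set, so $u=0$.
\end{proof}

The following global facts will also be needed; compare \cite{KT4}.

\begin{Lemma}\label{global facts}
Let $M$ be a complexity one space.
\begin{enumerate}
\item The set $\Delta_\tall$ is convex and open in $\Delta$. Both $\Delta$ and $\Delta_\tall$ are determined by the Duistermaat--Heckman measure.
\item The map $M_\tall/T\to\Delta_\tall$ is a trivial bundle of closed oriented surfaces. If $M$ is not tall, the fiber is a sphere.
\item The cohomological hypothesis of Theorem~\ref{lifting} holds for $M$. If the genus is zero, then $H^1(M/T)=0$ with integer or real coefficients.
\end{enumerate}
\end{Lemma}

\begin{proof}
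Flattenings show that $\Delta_\tall$ is open. Suppose that a short value $\alpha$ lies in the interior of a segment in $\Delta$. The image of its model is $\alpha+\fh^0$ plus a cone in $\fh^*$ that contains no line. So the segment is parallel to $\fh^0$, and its points near $\alpha$ are short. The short values form a closed set, so the entire segment is short. Hence $\Delta_\tall$ is convex.

The support of the measure is $\Delta$. Its density tends to zero at a short value, by Lemma~\ref{short model}. Near a tall value it is bounded below by a positive constant, because the fiber contains an orbit with model $Y_0\times\C$. This proves (1).

The bundle in (2) is locally trivial by Theorem~\ref{flat}, and its base is convex. Near a short value its fiber is $\CP^1$.

If $M$ is tall, (3) follows from (2). Otherwise, the fibers of the proper map $M/T\to\Delta$ are spheres and points, and $\Delta$ is convex. By the Leray spectral sequence, $H^1(M/T)=0$, and $H^2(M/T)$ injects into the sections of the sheaf whose stalks are the groups $H^2$ of the fibers. This sheaf is locally constant on the connected set $\Delta_\tall$ and has zero stalks elsewhere. So a section is determined by its value at any one tall point.
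\end{proof}

\section{From paintings to homeomorphisms}\label{sec:paint}

Two trivializations of $M_\tall/T$ differ by a map from the convex set $\Delta_\tall$ to a space of homeomorphisms of surfaces. Contracting $\Delta_\tall$ shows that they give equivalent paintings. We now prove that, conversely, every painting in this class comes from a trivialization.

\begin{Proposition}\label{graph}
Suppose that the painting of $M$ is equivalent to $f\colon S\to\Sigma$. Then there is a trivialization $M_\tall/T\cong\Sigma\times\Delta_\tall$ that carries the skeleton of $M$ onto $(f,\Phi)(S)$ and preserves labels.
\end{Proposition}

\begin{proof}
We may assume that $S$ is the skeleton of $M$, and that $f_t$ is a homotopy through paintings from the painting $f_0$ of some trivialization to $f_1=f$. It is enough to find a continuous map $g\colon\Delta_\tall\to\Homeo^+(\Sigma)$ with $g(\Phi(p))f_0(p)=f_1(p)$ for all $p\in S$.

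Let $V\subseteq\Delta_\tall$ be open and let $J\subseteq[0,1]$ be an interval. Say that a continuous map $k\colon V\times J\to\Homeo^+(\Sigma)$ \emph{tracks} the homotopy if $k(\Phi(p),t)\inv f_t(p)$ is independent of $t\in J$ for each $p\in S|_V$.

Such maps exist near every $(\alpha,t_0)$. Indeed, by Theorem~\ref{flat}, for small $V$ the space $S|_V$ is a finite disjoint union of pieces $S_i$, each of which has one point over $\alpha$ and is embedded by $\Phi$ as a closed subset of $V$. For small $V$ and $J$, the sets $f_t(S_i)$ lie in open discs $D_i\cong\R^2$ with disjoint closures. By the Tietze theorem, $(\Phi(p),t)\mapsto f_t(p)$, for $p\in S_i$, extends to a map $\sigma_i\colon V\times J\to D_i$. With the radial identification of $D_i$ with $\R^2$, translations extend to $\Sigma$ by the identity. Let $k$ be translation by $\sigma_i$ on each $D_i$.

Tracking maps over adjacent intervals can be joined, after one of them is multiplied on the right by a function of $x\in V$. We thus get a countable locally finite cover $\{V_i\}$ with tracking maps $k_i$ on $V_i\times[0,1]$. Let $\{\lambda_i\}$ be a subordinate partition of unity, and put $t_i=\lambda_1+\dots+\lambda_i$ and $t_0=0$. The map $g_i(x)=k_i(x,t_i(x))\,k_i(x,t_{i-1}(x))\inv$ extends by the identity to $\Delta_\tall$. Over $x$ it carries $f_{t_{i-1}(x)}$ to $f_{t_i(x)}$. The locally finite product $g=\cdots g_2g_1$ is the required map.
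\end{proof}

\section{Smoothing near one fiber}

In this section we state the main technical result and prove it over small balls. For the existence theorem we must allow spaces that are only locally quotients.

\begin{Definition}
A \textbf{local quotient} over an open set $W\subseteq\ft^*$ is a space $N$ over $W$, together with identifications $N|_{V_i}\cong M_i/T$ over an open cover of $W$. Here each $M_i$ is a complexity one space over $V_i$ or is empty, the transition maps are $\Phi$-diffeomorphisms, and the Duistermaat--Heckman functions agree on overlaps.

Let $N$ and $N'$ be local quotients with the same Duistermaat--Heckman function. A \textbf{skeletal homeomorphism} is a homeomorphism between their tall parts that preserves $\Phi$ and the orientations of the fibers, and that carries the skeleton onto the skeleton, preserving labels.
\end{Definition}

A \textbf{family} $h$ is a continuous family of skeletal homeomorphisms $h_b$, where $b$ ranges over a cube $B$. It is \textbf{smooth} at $(x,b)\in W\times B$ if every orbit over $x$, whether $x$ is tall or short, has a neighborhood on which $h_{b'}$ is induced, for $b'$ near $b$, by \PhiT-diffeomorphisms that depend smoothly on $b'$. Thus a skeletal homeomorphism that is smooth everywhere extends over the short fibers to a $\Phi$-diffeomorphism.

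Families can be composed and inverted. Moreover, one may replace a parameter by a smooth function $\lambda(x)$ of the moment value. These operations preserve smoothness. For the last one, note that if $\tilde h_s$ are local lifts, then $y\mapsto\tilde h_{\lambda(\Phi(y))}(y)$ is a lift, and its inverse is given by the same formula applied to $\tilde h_s\inv$.

\begin{Proposition}\label{smoothing}
Let $N$ and $N'$ be local quotients over $W$ with the same Duistermaat--Heckman function. Let $C\subseteq B$ be closed, and let $h$ be a family that is smooth near $W\times C$. Then there is a deformation of $h$ through families, stationary near $W\times C$, that ends at a smooth family.
\end{Proposition}

We call such a deformation a \textbf{smoothing} of $h$ over $W$. The local statement is the following.

\begin{Lemma}\label{local smoothing}
In the situation of Proposition~\ref{smoothing}, $h$ has a smoothing over some neighborhood of each $\alpha\in W$.
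\end{Lemma}

We may assume that $\alpha$ is in the moment image. If $\alpha$ is tall, choose flattenings $\Sigma\times A$ and $\Sigma'\times A$ of $N$ and $N'$ over a ball $V$ about $\alpha$. If $\alpha$ is short, Lemma~\ref{same model} lets us identify both $N|_V$ and $N'|_V$ with $(Y/T)|_V$ for one short model $Y$. We then use the trivialization of Lemma~\ref{short model}, with $\Sigma=\Sigma'=\CP^1$. In both cases the two trivializations have a common center $c$, and they still have one after $V$ is shrunk. We write
\[
h_b(p,x)=(g_{b,x}(p),x).
\]

A family is \textbf{rigid} if $g_{b,x}=g_b$ is independent of $x$ and the following holds. For tall $\alpha$, the $g_b$ form a smooth family of diffeomorphisms that are rotations, in the coordinates $w_i$, on a fixed neighborhood of each $q_i$. For short $\alpha$, the $g_b$ form a smooth family in the group $K$ of rotations of $\CP^1$ that fix $S_c$ pointwise.

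Rigid families are smooth. Near a central orbit, the rotations are induced by $(S^1)^{n+1}$, or by $\UU(2)$ when $K=\SO(3)$. Elsewhere we use the model $Y_0\times\C$, whose coordinate on $\C$ we call $\zeta$. By Schwarz's theorem \cite{Sch}, its invariant smooth functions, with parameters, are smooth functions of $\Phi$, $\zeta$, and the parameters. Hence, away from the $q_i$, a family is smooth exactly if the $g_{b,x}$ are diffeomorphisms that depend smoothly on $(b,x)$. A lift is given by $(y,\zeta)\mapsto(y,g_{b,\Phi(y)}(\zeta))$.

We deduce Lemma~\ref{local smoothing} from two lemmas, whose proofs occupy the rest of the section.

\begin{Lemma}\label{smooth to rigid}
After $V$ is shrunk, a smooth family with a compact set of parameters can be deformed smoothly, through smooth families, to a rigid family.
\end{Lemma}

\begin{Lemma}\label{continuous to rigid}
A family over $V$ that is rigid for $b$ near $C$ can be deformed to a rigid family, by a deformation that is stationary for $b$ near $C$.
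\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{local smoothing}]
Shrink $V$ so that $h$ is smooth near $V\times C'$, where $C'$ is a compact neighborhood of $C$. Let $h_{b,s}$, for $b\in C'$ and $0\le s\le1$, be the deformation of Lemma~\ref{smooth to rigid}. Choose a smooth function $\lambda\colon B\to[0,1]$ that is supported in the interior of $C'$ and equals $1$ near $C$. Put $k_b=h_{b,\lambda(b)}$, which we interpret as $h_b$ outside $C'$.

The family $a_b=k_b\inv h_b$ is smooth on all of $B$, because it is the identity off the support of $\lambda$. The family $k$ is rigid near $C$, so Lemma~\ref{continuous to rigid} gives a deformation $k_{b,t}$ of it to a rigid family. Then $k_{b,t}\,a_b$ is a smoothing of $h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{smooth to rigid}]
\emph{Step 1: linearizing at a central orbit.}
Consider the short orbit over $\alpha$, or one of the exceptional orbits over $\alpha$. Its image under $h_b$ is locally constant in $b$ and has the same label. So we may regard $h_b$ as a germ of a map of $Y/T$ that fixes the central orbit. Locally in $b$, choose a lift. Using a local section of $T\to T/H$, write the lift as
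\[
[t,z,\nu]\mapsto[t\,\tau(z,\nu),\,\zeta(z,\nu),\,\nu],
\]
where $\tau$ is $H$-invariant, $\zeta$ is $H$-equivariant, and $\zeta(0,0)=0$. The coordinate $\nu$ is preserved because $\Phi$ is. Conjugating by $\mu_s$ gives
\[
[t,z,\nu]\mapsto[t\,\tau(sz,s^2\nu),\,s\inv\zeta(sz,s^2\nu),\,\nu].
\]
This extends smoothly to $s=0$, where it becomes $[t\,\tau(0,0),\Lambda z,\nu]$ with $\Lambda=\partial_z\zeta(0,0)$. The map $\Lambda$ lies in the group $L$ of orientation preserving real linear automorphisms of $\C^{n+1}$ that commute with $H$ and preserve $\Phi_H$. A different lift changes $\Lambda$ only by an element of $H$.

The character group of $H$ is $\Z^{n+1}/\Z\xi$, and the $j$th coordinate has character $e_j$. Since the central orbit is short or exceptional, $\xi\ne\pm e_j$. So, up to order and sign, two coordinates have equal characters only if $\xi=e_0-e_1$, and conjugate characters only if $\xi=e_0+e_1$. A coordinate has a real character only if $\xi=2e_0$, and has weight zero only if $\xi$ is a multiple of $e_0$. By Schur's lemma, $L=(S^1)^{n+1}$ except in the following cases, where $L$ is the product of the listed group with the diagonal torus of the remaining coordinates:
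\[
\begin{array}{c|cccc}
\xi & e_0-e_1 & e_0+e_1 & 2e_0 & me_0,\ m\ge3\\ \hline
 & \UU(2) & \UU(1,1) & \GL^+_2(\R) & \C^\times
\end{array}
\]
Here $\UU(1,1)$ acts on $(z_0,\bar z_1)$. In every case the polar decomposition $\Lambda=\Lambda_0e^X$ gives a path $\Lambda_0e^{sX}$ in $L$ from $\Lambda$ to an orthogonal map $\Lambda_0$, and this construction commutes with multiplication by $H$. The map $\Lambda_0$ lies in $(S^1)^{n+1}$, unless $\xi=e_0-e_1$, when it lies in $\UU(2)\times(S^1)^{n-1}$. So it induces a rotation of the coordinate $P$ in the tall case, and an element of $K$ in the short case.

Concatenate the two deformations and reparametrize them smoothly. On the quotient we get germs $\gamma_{b,s}$ that do not depend on the lifts, with $\gamma_{b,0}=h_b$ and with $\gamma_{b,1}$ a rotation. Locally in $b$, they have lifts that are smooth in $(b,s)$. By compactness, they are defined on a fixed neighborhood of the central orbit. If $\alpha$ is short, this neighborhood contains the preimage of a ball, and we are done.

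\emph{Step 2: cutting off.}
Let $\alpha$ be tall. The isotopy of germs $h_b\inv\gamma_{b,s}$ starts at the identity and fixes the central orbit. The velocity fields of its local lifts are invariant and annihilate $\Phi$. Patch these fields by a partition of unity in $b$, and multiply by an invariant cut-off function that equals $1$ near the central orbit and has small compact support. The resulting field integrates to \PhiT-diffeomorphisms; let $\phi_{b,s}$ be the induced maps of the quotient.

Near the central orbit, $\phi_{b,s}=h_b\inv\gamma_{b,s}$. Indeed, on the free orbits the quotient is a manifold and both isotopies have the same velocity field, and the free orbits are dense. Do this at each $q_i$, with disjoint supports, and deform $h_b$ to $h_b\phi_{b,1}$.

\emph{Step 3: removing the dependence on $x$.}
After $V$ is shrunk, $g_{b,x}$ is now a rotation on a fixed disc about each $q_i$, through an angle that is independent of $x$. Elsewhere it is smooth in $(b,x)$. So the maps $g_{b,\alpha+s(x-\alpha)}$, as $s$ goes from $1$ to $0$, give a smooth deformation to a rigid family.
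\end{proof}

\begin{proof}[Proof of Lemma~\ref{continuous to rigid}]
Replace $g_{b,x}$ by $g_{b,c+s(x-c)}$, and let $s$ go from $1$ to $0$. By \eqref{center}, this map carries $S_x$ to $S'_x$ and preserves labels when $s>0$. Since these sets are finite, the same holds for $s=0$ by continuity. So this is a deformation through families, and it is stationary near $C$. It ends at $g_b\times\id$, where $g_b=g_{b,c}$ carries $S_c$ to $S'_c$ and preserves labels.

Conversely, for any orientation preserving homeomorphism $g$ with this last property, $g\times\id$ is skeletal. In the tall case this holds because the label of $q_i$ determines the model $Y_i$. In the short case it holds because $g$ fixes $S_c$ pointwise, by Lemma~\ref{short model}(3). It therefore remains to deform the maps $g_b$, keeping them fixed near $C$.

If $\alpha$ is short, use Theorem~\ref{surfaces}(2) to deform the $g_b$ into $K$, and then approximate the resulting map $B\to K$ by a smooth one.

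If $\alpha$ is tall, use Theorem~\ref{surfaces}(1) and smooth approximation to make $g_b$ a smooth family of diffeomorphisms. At each $q_i$, deform the germ of $g_b$ to its derivative through the maps $s\inv g_b(sw)$, and then to a rotation by the polar decomposition in $\GL_2^+(\R)$. Cut off this isotopy as in Step 2 above. For $b$ near $C$, the map $g_b$ is already a rotation on a fixed disc. If the cut-off function is supported in that disc, then the deformation is stationary for these $b$.
\end{proof}

\section{Smoothing globally}

We now deduce Proposition~\ref{smoothing} from Lemma~\ref{local smoothing}. Call a closed set $Z\subseteq W$ \textbf{good} if the following holds for all $B$ and $C$: every family that is defined over a neighborhood $O$ of $Z$, and is smooth near $O\times C$, has a smoothing over a smaller neighborhood of $Z$.

\begin{Lemma}\label{patch}
Let $Z_1$ and $Z_2$ be closed subsets of $W$ whose intersection is good. If $h$ has a smoothing near $Z_1$ and a smoothing near $Z_2$, then it has a smoothing near $Z_1\cup Z_2$.
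\end{Lemma}

\begin{proof}
Let $h^1_t$ and $h^2_t$ be smoothings over neighborhoods $O_1$ and $O_2$. We suppress the parameter $b$. Define a path $k_s$, for $0\le s\le1$, as follows. It equals $h^1_1$ on $[0,\frac14]$, runs backwards along $h^1$ to reach $k_{1/2}=h$, runs forwards along $h^2$, and equals $h^2_1$ on $[\frac34,1]$. It is defined over $O_1$ for $s\le\frac12$ and over $O_2$ for $s\ge\frac12$.

Over $O_1\cap O_2$, this is a family with parameter cube $B\times[0,1]$, and it is smooth near $(C\times[0,1])\cup(B\times\{0,1\})$. By hypothesis it has a smoothing $k_{s,t}$, relative to this closed set, over a neighborhood $O$ of $Z_1\cap Z_2$. Shrink $O_1$ and $O_2$ so that $O_1\cap O_2\subseteq O$. Let $\{1-\lambda,\lambda\}$ be a smooth partition of unity on $O_1\cup O_2$ subordinate to $\{O_1,O_2\}$.

Over $x$, deform $h$ first through $k_{(1-t)/2+t\lambda(x)}$ and then through $k_{\lambda(x),t}$. Where $\lambda=0$, the first stage is a reparametrization of $h^1$ and the second is stationary. Where $\lambda=1$, the same is true with $h^2$. So the deformation is defined over all of $O_1\cup O_2$. It is stationary near $C$, and it ends at the smooth family $k_{\lambda(x),1}$.
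\end{proof}

\begin{proof}[Proof of Proposition~\ref{smoothing}]
We prove by induction on $m$ that every closed, locally finite polyhedron $Z\subseteq W$ of dimension at most $m$ is good. Since $W$ is itself such a polyhedron, this suffices. The empty set is good.

Let $h$ be a family near $Z$. By Lemma~\ref{local smoothing}, we can triangulate $Z$ so finely that $h$ has a smoothing near each closed simplex. By induction, it has a smoothing over a neighborhood $O$ of the union of the simplices of dimension less than $m$. In the interior of each $m$-simplex $\sigma$, choose a concentric simplex $\sigma'$ with $\sigma\smallsetminus\operatorname{int}\sigma'\subset O$. Put
\[
Z_1=\bigcup\sigma',\qquad Z_2=Z\smallsetminus\bigcup\operatorname{int}\sigma' .
\]
The $\sigma'$ have disjoint neighborhoods, so $h$ has a smoothing near $Z_1$. It has one near $Z_2$ because $Z_2\subset O$. The intersection $\bigcup\partial\sigma'$ is good by induction. Now apply Lemma~\ref{patch}.
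\end{proof}

\section{Proof of the Global Uniqueness Theorem}

\noindent\textbf{Theorem~\ref{thm:unique}.}
\emph{Two complexity one spaces over $U$ are isomorphic if and only if they have the same Duistermaat--Heckman measure and equivalent paintings.}

\begin{proof}
The conditions are clearly necessary. Suppose that $M$ and $M'$ satisfy them. By Lemma~\ref{global facts}(1), they have the same moment image and the same tall values. Applying Proposition~\ref{graph} to both spaces with the same painting, we get a skeletal homeomorphism from $M_\tall/T$ to $M'_\tall/T$. Proposition~\ref{smoothing}, with $B$ a point and $C$ empty, deforms it to one that extends to a $\Phi$-diffeomorphism $M/T\to M'/T$. By Lemma~\ref{global facts}(3) and Theorem~\ref{lifting}, the spaces are isomorphic.
\end{proof}

\section{Proof of the Global Existence Theorem}

\noindent\textbf{Theorem~\ref{thm:exist}.}
\emph{A triple $(\Delta,\rho,S)$ and a painting $f\colon S\to\Sigma$ arise from a complexity one space over $U$ if and only if the triple is admissible and, in case $\rho$ vanishes somewhere, $\Sigma$ is a sphere.}

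\medskip
As in \cite{KT3}, we glue the quotients first, then the manifolds, and last the symplectic forms.

\begin{proof}
Necessity follows from Theorem~\ref{tall existence}, applied over small balls about tall values, and from Lemmas~\ref{short model} and~\ref{global facts}. When $\rho>0$, sufficiency is Theorem~\ref{tall existence}. So assume that $\Sigma=S^2$. Let $X=S^2\times\{\rho>0\}$, and regard the labelled subset $(f,\Phi)(S)$ as its skeleton. A \emph{solution} over an open set $W\subseteq U$ is a local quotient $N$ over $W$ with Duistermaat--Heckman function $\rho$, together with a skeletal homeomorphism $\theta$ from the tall part of $N$ to $X|_W$.

\emph{Step 1: local solutions.}
Off $\Delta$, the empty space is a solution. Over a ball on which (T) holds, Theorem~\ref{tall existence} and Proposition~\ref{graph} give a solution. Over a ball $V$ on which (S) holds, take the short model $Y|_V$. Write the points of its skeleton as pairs $(p,x)$, as in Lemma~\ref{short model}. By \eqref{center}, the maps
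\[
(p,x)\mapsto f(p,c+s(x-c)),\qquad 0\le s\le 1,
\]
form a homotopy through paintings. For $s=0$, the painting is constant on each of the at most two components, and its values on them are distinct. So the restriction of $f$ is equivalent to the painting of $Y|_V$, and Proposition~\ref{graph} gives a solution.

\emph{Step 2: gluing the quotients.}
Let $(N_1,\theta_1)$ and $(N_2,\theta_2)$ be solutions over $W_1$ and $W_2$. Over $W_1\cap W_2$, Proposition~\ref{smoothing} deforms $h_0=\theta_2\inv\theta_1$, through skeletal homeomorphisms $h_t$, to a $\Phi$-diffeomorphism $h_1$. Glue $N_1$ to $N_2$ by $h_1$. Let $\{1-\lambda,\lambda\}$ be a partition of unity subordinate to $\{W_1,W_2\}$. Define $\theta$ to be $\theta_2h_{\lambda(x)}$ on $N_1|_{W_1\cap W_2}$. This agrees with $\theta_1$ where $\lambda=0$, and with $\theta_2$, under the gluing, where $\lambda=1$. So it extends to a solution over $W_1\cup W_2$.

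Since $U$ has finite covering dimension, it is a union of finitely many open sets, each of which is a disjoint union of open sets that carry solutions. Hence there is a solution $(N,\theta)$ over $U$.

\emph{Step 3: gluing the manifolds.}
Choose a locally finite cover of $\Delta$ by balls $V_i\subseteq U$ with $N|_{V_i}=M_i/T$, and a subordinate partition of unity $\{\lambda_i\}$. We regard each $\lambda_i$ as a function on $M_j$ by composing it with $\Phi$. The intersections of the sets $V_i\cap\Delta$ are convex, so the nerve of this cover is contractible. By Lemma~\ref{global facts}, over each nonempty intersection $N$ is connected and $H^1(N)=0$.

By Theorem~\ref{lifting}, the transition maps lift to \PhiT-diffeomorphisms $g_{ij}$ from $M_j$ to $M_i$ over $V_i\cap V_j$; we take $g_{ji}=g_{ij}\inv$. The composite $g_{ij}g_{jk}g_{ki}$ is the action of a smooth invariant $T$-valued function. These functions form a \v Cech cocycle, and since $H^1=0$ we can write them as $\exp a_{ijk}$. The coboundary $\delta a$ is a 3-cocycle of the nerve with values in $\ell$. The nerve is contractible, so after changing the $a_{ijk}$ by elements of $\ell$ we have $\delta a=0$. The partition of unity now gives smooth invariant functions $b_{ij}$ with $a=\delta b$.

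The maps $\exp(-b_{ij})\cdot g_{ij}$ satisfy the cocycle condition. They glue the $M_i$ into a connected oriented $T$-manifold $M$ with $M/T=N$ and with a proper map $\Phi\colon M\to U$.

\emph{Step 4: gluing the symplectic forms.}
Let $\omega_i$ be the symplectic form of $M_i\subseteq M$. By Theorem~\ref{lifting}, $\omega_i-\omega_j=d\beta_{ij}$ for basic one-forms $\beta_{ij}=-\beta_{ji}$. Basic forms compute the real cohomology of the quotient \cite[Remark 3.4]{KT1}. So $\delta\beta=d\gamma$ for invariant functions $\gamma_{ijk}$, and $\delta\gamma$ is a 3-cocycle with constant real values. As in Step 3, after changing $\gamma$ by constants we have $\gamma=\delta\epsilon$ for invariant functions $\epsilon_{ij}$. Replacing $\beta$ by $\beta-d\epsilon$, we may assume that $\delta\beta=0$. The formula
\[
\omega=\omega_i-d\Big(\sum_j\lambda_j\beta_{ij}\Big)
=\sum_j\lambda_j\omega_j-\sum_jd\lambda_j\wedge\beta_{ij}
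\]
is then independent of $i$. It defines a closed invariant two-form on $M$ with moment map $\Phi$.

On $\ker d\Phi$, the form $\omega$ equals $\sum_j\lambda_j\omega_j$. Suppose that $\iota(v)\omega=0$. The moment map equation gives $d\Phi(v)=0$, so $v$ is tangent to the orbit by Lemma~\ref{slice}. But then $\iota(v)\omega_i=\iota(v)\omega=0$, so $v=0$. Thus $\omega$ is symplectic.

By Lemma~\ref{slice}, $\omega$ and $\omega_i$ define the same labels and the same orientations of the reduced spaces. They differ by the differential of a basic one-form, so they give the regular reduced spaces the same area. Hence the Duistermaat--Heckman function of $M$ is $\rho$. The trivialization $\theta$ shows that its painting is $f$.
\end{proof}

\section{Application to six dimensional manifolds}

\noindent\textbf{Theorem~\ref{thm:six}.}
\emph{Let $M$ and $M'$ be six dimensional GKM complexity one spaces with connected stabilizers and isomorphic graphs. Assume that no line segment lies in the moment images of three different edges. Then $M$ and $M'$ are isomorphic.}

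\begin{proof}
The moment values and weights at the fixed points determine the Duistermaat--Heckman measure \cite[Chapter 3]{GLS}. The preimage of a side of the polygon $\Delta$ is a connected submanifold fixed by a circle, so by the GKM condition it is a two-sphere. Hence $\partial\Delta$ consists of short values, and the genus is zero.

Over the interior of $\Delta$, the exceptional orbits are those that are not free \cite[Corollary 4.7]{KT1}. Since the stabilizers are connected, the skeleton is the part of the graph that lies over the interior. The label along an edge is determined by the weights at either of its ends. So we may identify the two skeleta. By Theorem~\ref{thm:unique}, it is enough to show that any two paintings $S\to S^2$ are homotopic through paintings.

Choose a finite set $F\subset\Phi(S)$ that contains the images of the vertices of $S$, and whose complement in $\Phi(S)$ is a disjoint union of open segments. We choose it so that over each segment $S$ consists of a constant number $k$ of sheets. By hypothesis, $k\le2$. These sheets remain distinct over an endpoint in $F$, because $\Phi$ is locally one-to-one on $S$.

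Let $\mathcal C_k$ be the space of ordered $k$-tuples of distinct points of $S^2$. A painting consists of a point of some $\mathcal C_j$ for each point of $F$, and a compatible path in $\mathcal C_k$ along each segment. Every $\mathcal C_j$ is path connected, so we can construct the homotopy over $F$. The spaces $\mathcal C_1=S^2$ and $\mathcal C_2\simeq S^2$ are simply connected, so the homotopy extends over the segments.
\end{proof}

\begin{Example}\label{ex:TW}
Tolman \cite{To} constructed a six dimensional complexity one space with no invariant K\"ahler structure by gluing pieces of two other spaces. Woodward \cite{W} gave a variant of this gluing, and also an example with the same X-ray that is obtained by surgery on a flag manifold. (The X-ray is the collection of moment images of the closures of the orbit type strata.) These spaces are GKM with connected stabilizers, their X-rays determine their graphs, and no two edges overlap in a segment; see \cite[\S\S3--4]{GKZ1}, where the dependence on the gluing map and the equivariant comparison are raised as questions.

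By Theorem~\ref{thm:six}, any two of these spaces with the same X-ray are equivariantly symplectomorphic. In particular, Tolman's space does not depend on the gluing map.
\end{Example}

\end{document}
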